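\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\Ab}{\overline{A}}

\begin{document}

\title[The stable monoid of finite idempotent algebras]{The stable monoid of finite idempotent algebras: unique factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite idempotent algebra is a direct product of directly indecomposable algebras in only one way, up to order and isomorphism. This answers a long-standing question of universal algebra. One reduction in the proof parallels the method by which Borceux, Campanini and Gran construct the stable category of preorders. Products of projection algebras play the role of trivial objects, and partial morphisms with clopen domain show that the indecomposable trivial objects are prime. Modulo the trivial objects, any two decompositions into two factors are shown to have a common refinement. The same argument gives unique factorization for every finite algebra that has a one-element subalgebra and a Taylor term.
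\end{abstract}

\maketitle

\section*{Introduction}

In the article \cite{BCG} Borceux, Campanini and Gran, building on work of Facchini and Finocchiaro \cite{FF}, attach a \emph{stable category} to the internal preorders of a pretopos. Two features of their construction have analogues here:
\begin{enumerate}
\item a class $\Z$ of trivial objects is singled out, and one passes to a quotient where these objects vanish and classical arguments become available;
\item the information lost in the quotient is controlled by partial morphisms whose domains are clopen subobjects of a preorder.
\end{enumerate}
These analogues occur in a problem on direct products.

A finite algebra is \emph{uniquely factorable} if its decomposition into directly indecomposable factors is unique up to order and isomorphism. The classical sufficient conditions combine the existence of a one-element subalgebra with a further hypothesis. This can be the permutability of congruences (Birkhoff and Ore, see \cite[Chapter~5]{MMT}), the modularity of the congruence lattice (J\'onsson \cite{Jon}), or a binary operation for which the given element is neutral (J\'onsson and Tarski \cite{JT}). A one-element subalgebra alone does not suffice.

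It is a long-standing question whether it suffices that \emph{every} element be a subalgebra, that is, whether every finite \emph{idempotent} algebra is uniquely factorable (see \cite[Chapter~5]{MMT}, and \cite{Jon} for the early history of the subject). Besides the cases above, a positive answer is known in the presence of a semilattice operation \cite{CJT}, and for idempotent semigroups by a theorem of McKenzie \cite{McK2}. Lov\'asz \cite{Lov} proved the cancellation law. To our knowledge the general case has remained open. Its relational analogue is false: for the two-element chain $X$, the isomorphism of posets
$$(1+X+X^2)\times(1+X^3)\cong(1+X)\times(1+X^2+X^4)$$
has no common refinement (compare \cite{NH}).

In the present work we answer the question positively, for an arbitrary signature (Theorem \ref{main}). Our trivial objects are the products of algebras whose operations are projections. They occur as direct factors, whereas the stable category of \cite{BCG} discards direct summands; accordingly we borrow the terminology of that article, but none of its theorems. Each choice of projections defines a preorder on every algebra. In Section \ref{sec-clopen} we use partial morphisms with clopen domain to prove that the indecomposable trivial objects are prime. This reduces the problem to the \emph{stable monoid} of algebras modulo trivial factors (Section \ref{sec-stable}).

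Every algebra $A$ has a canonical quotient $\Ab$ whose fibres are trivial objects. The main step is Section \ref{sec-displacements}, where the endomorphisms that measure the discrepancy between two decompositions of $A$ are shown to induce an abelian group of permutations of $\Ab$. In Section \ref{sec-weights} we study how this group acts on the homomorphisms that lift to $A$. Fitting's lemma then gives refinement in the stable monoid (Proposition \ref{refinement}). As a by-product, the finite algebras with a one-element subalgebra are uniquely factorable in any variety with a Taylor term (Theorem \ref{taylor}). For congruence modular varieties this follows from \cite{Jon}.

Several other ideas are classical. Decomposition operations come from \cite{CJT}, and the counting of homomorphisms from \cite{Lov}. The plan of refining a canonical quotient and restoring multiplicities afterwards is McKenzie's \cite{McK1, McK2}. Our abelian group plays the role of the centre in \cite{JT}. The proof of Lemma \ref{invariance} is a finite version of the difference argument behind the Darmois--Skitovich theorem, and the final reduction follows Nagata's criterion for factoriality.

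\section{Preliminary notions}

We shall use the following result.

\begin{theorem}[Lov\'asz \cite{Lov}; see also {\cite[Chapter~5]{MMT}}]\label{lovasz}
Let $A$ and $B$ be finite algebras of the same signature. If $|\hom(T,A)|=|\hom(T,B)|$ for every finite algebra $T$ of that signature, then $A\cong B$. In particular, if $C$ is finite and has a one-element subalgebra, then $A\times C\cong B\times C$ implies $A\cong B$.
\end{theorem}

\noindent{\bf Convention.} We fix a signature, possibly infinite, of operation symbols of positive finite arity. Unless the contrary is stated, an \emph{algebra} is finite, non-empty and idempotent: $f(x,\dots,x)=x$ for every symbol $f$. Hence constant maps are homomorphisms, and congruence classes are subalgebras.
\vspace{3mm}

We say that $B$ \emph{divides} $A$ if $A\cong B\times C$ for some $C$. An algebra with more than one element is \emph{indecomposable} if it is not a product of two smaller algebras. It is \emph{prime} if, whenever it divides a product of two algebras, it divides one of them.

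A binary operation $p$ on a non-empty set $X$ is \emph{rectangular} if
$$p(x,x)=x,\qquad p(p(x,y),z)=p(x,z)=p(x,p(y,z)).$$
Equivalently, there is a bijection $X\cong X_1\times X_2$ under which
$$p((x_1,x_2),(y_1,y_2))=(x_1,y_2).$$
The operation $p^c(x,y)=p(y,x)$ is then rectangular too. A self-map of $X$ that commutes with $p$ has the form $g_1\times g_2$. The rectangular operation given by a direct decomposition of an algebra $A$ is a homomorphism $A\times A\to A$, called a \emph{decomposition operation}.

A \emph{letter} is a pair $(f,i)$, where $f$ is a symbol of arity $n$ and $1\le i\le n$. A \emph{translation of type} $(f,i)$ of $A$ is a map
$$x\longmapsto f(c_1,\dots,c_{i-1},x,c_{i+1},\dots,c_n)\qquad(c_k\in A).$$
For a word $w=a_1\cdots a_\ell$ in the letters, a translation of type $w$ is a composite $t_1\circ\dots\circ t_\ell$ with $t_k$ of type $a_k$. A word is \emph{mixed} if it contains two letters $(f,i)$ and $(f,j)$ with the same symbol and with $i\ne j$. They need not be adjacent.

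\begin{definition}
For $x,y\in A$ we write $x\,\vartheta_A\,y$ if $t(x)=t(y)$ for every translation $t$ of mixed type. The algebra $A$ is \emph{$\Z$-trivial} if $\vartheta_A=A\times A$.
\end{definition}

\begin{lemma}\label{theta}
The relation $\vartheta_A$ is a congruence whose classes are $\Z$-trivial, and $\vartheta_{B\times C}=\vartheta_B\times\vartheta_C$. In particular, $B\times C$ is $\Z$-trivial if and only if $B$ and $C$ are.
\end{lemma}

\begin{proof}
A mixed word stays mixed when a letter is appended. So the equivalence relation $\vartheta_A$ is preserved by all translations, and is a congruence. A translation of mixed type of a class is the restriction of one of $A$, hence is constant. Finally, the translations of type $w$ of $B\times C$ are exactly the products of a translation of type $w$ of $B$ and one of $C$.
\end{proof}

A \emph{selector} $\tau$ chooses one letter $(f,\tau(f))$ for every symbol $f$. We write $n_\tau$ for the $n$-element algebra in which each $f$ is the projection onto the argument $\tau(f)$. The next result identifies the $\Z$-trivial algebras with the finite rectangular algebras of \cite{PR}.

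\begin{Prop}\label{trivial}
An algebra is $\Z$-trivial if and only if it is a product of algebras of the form $n_\tau$, with $n$ a prime number.
\end{Prop}

\begin{proof}
A mixed word contains a letter not chosen by $\tau$, and the translations of $n_\tau$ of that type are constant. Thus $n_\tau$ is $\Z$-trivial.

Conversely, by Lemma \ref{theta} it suffices to treat an indecomposable $\Z$-trivial algebra $A$. Let $f$ have arity $k$. Write $x\,\theta_i\,y$ if $t(x)=t(y)$ for all translations $t$ whose type begins with $(f,i)$. Each $\theta_i$ is a congruence. If $x\,\theta_i\,y$ for all $i$, then changing one argument at a time gives $x=f(x,\dots,x)=f(y,\dots,y)=y$. Moreover
$$f(x_1,\dots,x_k)\ \theta_i\ f(x_i,\dots,x_i)=x_i,$$
because the translations of type $(f,i)v(f,j)$ are constant for $j\ne i$ and any word $v$. Hence $A\cong\prod_i A/\theta_i$, and $f$ is the $i$-th projection on $A/\theta_i$. As $A$ is indecomposable, $f$ is a projection on $A$. So $A\cong n_\tau$ for some $n$ and $\tau$, and $n$ is prime since $(ab)_\tau\cong a_\tau\times b_\tau$.
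\end{proof}

\section{Clopen subsets}\label{sec-clopen}

\noindent{\bf Convention.} In this section a selector $\tau$ is fixed. A translation of type $(f,i)$ is \emph{principal} if $i=\tau(f)$, and \emph{secondary} otherwise.
\vspace{3mm}

We equip an algebra $A$ with the preorder generated by the pairs $(x,t(x))$ with $t$ principal. As in \cite{FF, BCG}, a subset is \emph{clopen} if it is closed both upwards and downwards. The minimal non-empty clopen subsets are the connected \emph{components} of the preorder, and they partition $A$. The element $f(x_1,\dots,x_k)$ lies in the component of $x_{\tau(f)}$, so every non-empty clopen subset is a subalgebra.

\begin{definition}
A \emph{partial $\tau$-morphism} of $A$ is a map $\varphi\colon U\to A$, with $U$ clopen in $A$, such that for all $x\in U$
$$t(\varphi(x))=\begin{cases}\varphi(t(x))&\text{if $t$ is principal,}\\ t(x)&\text{if $t$ is secondary.}\end{cases}$$
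Two components $K$ and $K'$ are \emph{twins} if some partial $\tau$-morphism is a bijection from $K$ to $K'$.
\end{definition}

Such bijections are closed under composition and inverses, so being twins is an equivalence relation. Partial $\tau$-morphisms with disjoint domains can be glued together.

\begin{lemma}\label{twins}
The components of $B\times C$ are the sets $K\times L$, where $K$ is a component of $B$ and $L$ is a component of $C$. Two components $K\times L$ and $K'\times L'$ are twins if and only if $K,K'$ are twins and $L,L'$ are twins.
\end{lemma}

\begin{proof}
The set $K\times L$ is clopen. Let $t$ be a principal translation of $B$, with symbol $f$ and constants $c_k$, and let $y\in C$. The principal translation $t_y$ of $B\times C$ with constants $(c_k,y)$ sends $(x,y)$ to $(t(x),y)$, by idempotence. So each $K\times\{y\}$ lies in one component. The same holds for each $\{x\}\times L$, and therefore $K\times L$ is a component.

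A product of partial $\tau$-morphisms is again one, which gives one implication. Conversely, let $\varphi\colon K\times L\to K'\times L'$ be a bijective partial $\tau$-morphism. Fix $y\in L$ and write $\varphi(x,y)=(x',y')$ for $x\in K$. Secondary translations distinguish neither $x'$ from $x$ nor $y'$ from $y$. Hence, with $y'$ in position $\tau(f)$,
$$f(y,\dots,y',\dots,y)=f(y',\dots,y')=y'.$$
For $t$ and $t_y$ as above it follows that
$$\varphi(t(x),y)=t_y(x',y')=(t(x'),y').$$
Since $K$ is connected, $y'$ does not depend on $x$. So $x\mapsto x'$ is an injective partial $\tau$-morphism $K\to K'$. The same argument for $\varphi^{-1}$ gives $|K'|\le|K|$, hence $K$ and $K'$ are twins. By symmetry, so are $L$ and $L'$.
\end{proof}

\begin{lemma}\label{content}
The algebra $n_\tau$ divides $A$ if and only if $n$ divides the number of components in every class of twins of $A$.
\end{lemma}

\begin{proof}
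The components of $n_\tau$ are its $n$ points, and they are all twins. The condition is therefore necessary, by Lemma \ref{twins}.

Assume that it holds. Arrange the components in lists $K_1,\dots,K_n$ of twins, and for each list choose bijective partial $\tau$-morphisms $K_1\to K_s$. Let $U$ be the union of the first members of the lists. By gluing we get injective partial $\tau$-morphisms $\varphi_1,\dots,\varphi_n\colon U\to A$ whose images partition $A$. For $i=\tau(f)$ and $x_1,\dots,x_k\in U$ we have
$$f(\varphi_{s_1}(x_1),\dots,\varphi_{s_k}(x_k))=f(x_1,\dots,\varphi_{s_i}(x_i),\dots,x_k)=\varphi_{s_i}(f(x_1,\dots,x_k)).$$
Thus $(x,s)\mapsto\varphi_s(x)$ is an isomorphism $U\times n_\tau\to A$.
\end{proof}

\begin{Prop}\label{prime}
If $n$ is a prime number, then the algebra $n_\tau$ is prime.
\end{Prop}

\begin{proof}
Suppose that $n_\tau$ divides neither $B$ nor $C$. By Lemma \ref{content}, each of them has a class of twins whose size is not a multiple of $n$. By Lemma \ref{twins}, the product of these classes is a class of twins of $B\times C$. Its size is not a multiple of $n$, so $n_\tau$ does not divide $B\times C$.
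\end{proof}

\section{The stable monoid}\label{sec-stable}

\begin{definition}
Two algebras $A$ and $B$ are \emph{stably isomorphic}, written $A\sim B$, if $A\times Z\cong B\times Z'$ for some $\Z$-trivial algebras $Z$ and $Z'$. The \emph{stable monoid} is the monoid of $\sim$-classes under direct product. An algebra is \emph{reduced} if no $\Z$-trivial algebra with more than one element divides it.
\end{definition}

\begin{Prop}\label{reduced}
Every algebra $A$ is isomorphic to $A^*\times Z$ with $A^*$ reduced and $Z$ a $\Z$-trivial algebra, and $A^*$ is unique up to isomorphism. Moreover:
\begin{enumerate}
\item $(A\times B)^*\cong A^*\times B^*$;
\item $A\sim B$ if and only if $A^*\cong B^*$.
\end{enumerate}
\end{Prop}

\begin{proof}
For the existence, split off a $\Z$-trivial factor of maximal size. Now let $R\times Z\cong R'\times Z'$ be two decompositions of the required kind. We prove $R\cong R'$ by induction on $|Z|$. If $|Z|=1$, then $Z'$ divides $R$, so $|Z'|=1$. Otherwise $Z$ has a prime factor $n_\tau$, by Propositions \ref{trivial} and \ref{prime}. It does not divide $R'$, so it divides $Z'$, and we cancel it by Theorem \ref{lovasz}.

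The same two propositions show that a product of reduced algebras is reduced. This gives $(1)$, and $(2)$ follows from the existence and uniqueness of $A^*$.
\end{proof}

\section{The group of displacements}\label{sec-displacements}

\noindent{\bf Convention.} From now on we fix an algebra $A$, and write $\pi\colon A\to\Ab=A/\vartheta_A$ for the quotient map. By Lemma \ref{theta}, a decomposition operation of $A$ induces one of $\Ab$, which we denote by the same letter.

\begin{definition}
A \emph{family of displacements} of $A$ is a homomorphism
$$\Phi\colon Y\times Y\times A\to A,$$
where $Y$ is an algebra, such that $\Phi(y,y,x)=x$ for all $y$ and $x$. The maps $\Phi(y,y',-)$ are \emph{displacements}. We write $M$ for the set of all displacements of $A$.
\end{definition}

\begin{lemma}\label{monoid}
The set $M$ is a monoid under composition and a subalgebra of the power $A^A$. There are an algebra $Y$ and a surjective homomorphism $\phi\colon Y\times Y\to M$ with $\phi(y,y)=1$ for all $y$. For every symbol $f$, all $m_i\in M$ and all $x_i\in A$,
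\begin{equation}\label{action}
f(m_1x_1,\dots,m_nx_n)=f(m_1,\dots,m_n)\big(f(x_1,\dots,x_n)\big).
\end{equation}
\end{lemma}

\begin{proof}
The identity is a displacement. Two families $\Phi_1,\Phi_2$ with parameter algebras $Y_1,Y_2$ yield the family
$$((y_1,y_2),(y_1',y_2'),x)\longmapsto\Phi_1(y_1,y_1',\Phi_2(y_2,y_2',x)).$$
It contains the members of $\Phi_1$, those of $\Phi_2$, and their composites. So $M$ is a monoid and, being finite, it is exhausted by a single family $\Phi$. Put $\phi(y,y')=\Phi(y,y',-)$. Since $A$ is idempotent, $\phi$ is a homomorphism into $A^A$, and its image is $M$. Equation \eqref{action} now says that $\Phi$ is a homomorphism.
\end{proof}

Taking $x_i=m_i'x$ in \eqref{action} shows that $f\colon M^n\to M$ is a morphism of monoids. As in the Eckmann--Hilton argument, each letter $(f,i)$ therefore gives a monoid endomorphism
$$f_i(m)=f(1,\dots,1,m,1,\dots,1)$$
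of $M$, with $m$ in position $i$. The images of $f_i$ and $f_j$ commute elementwise when $i\neq j$, and
\begin{equation}\label{resolution}
f(m_1,\dots,m_n)=\prod_i f_i(m_i),\qquad m=\prod_i f_i(m).
\end{equation}
A word $w$ acts on $M$ by the composite of the endomorphisms given by its letters. For a translation $t$ of type $w$, equation \eqref{action} gives
\begin{equation}\label{translate}
t(mx)=w(m)\big(t(x)\big).
\end{equation}

The next lemma is where the finiteness of the parameter algebra $Y$ is essential.

\begin{lemma}\label{bijective}
If $w$ is mixed, then $w(m)$ is a permutation of $A$ for every $m\in M$.
\end{lemma}

\begin{proof}
Call a word $w$ \emph{active} if $w(m)$ fails to be a permutation for some $m\in M$. The \emph{shape} of a word is its sequence of operation symbols. Note that a composite of self-maps of the finite set $A$ is a permutation if and only if all its factors are. We first prove two facts.

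\smallskip
(a) \emph{If $uv$ is active and $f$ is any symbol, then $u(f,i)v$ is active for some $i$.}

Indeed, $uv(m)=\prod_i uf_iv(m)$ by \eqref{resolution}. Here $u$ and $v$ may be empty.

\smallskip
(b) \emph{There are at most $\log_2|Y|$ active words of any given shape.}

For the shape $(f^1,\dots,f^\ell)$, let $h$ be the term obtained by substituting $f^2$ in all arguments of $f^1$, then $f^3$ in all arguments of the result, and so on. Its variables are indexed by the words $w$ of this shape. By \eqref{resolution}, we have $h((m_w)_w)=\prod_w w(m_w)$ in $M$. Choose $y_w,y_w'\in Y$ for every $w$, in such a way that $w(\phi(y_w,y'_w))$ is not a permutation when $w$ is active.

For a set $J$ of active words, let $z_J\in Y$ be the value of $h$ when the variable $w$ is given the value $y'_w$ for $w\in J$, and $y_w$ for $w\notin J$. Let $J\ne J'$, say $w\in J'\setminus J$. Since $\phi$ is a homomorphism, $\phi(z_J,z_{J'})$ is a product having $w(\phi(y_w,y'_w))$ among its factors. So it is not the identity, and $z_J\ne z_{J'}$. Thus $J\mapsto z_J$ is injective, which proves (b).

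\smallskip
Now let $w$ be active, of shape $\sigma=(f^1,\dots,f^\ell)$. Consider the shape $\sigma^R$ made of $R$ consecutive blocks equal to $\sigma$, and let $W_1,\dots,W_k$ be its active words. Colour each block by the $k$-tuple of the restrictions of $W_1,\dots,W_k$ to that block. By (b), the number of colours is bounded independently of $R$. For large $R$ there are therefore $\ell$ blocks of the same colour. In the $s$-th of these blocks, mark the first occurrence of the symbol $f^s$.

By repeated use of (a), we can insert letters into $w$ to obtain an active word $W$ of shape $\sigma^R$ that carries the $s$-th letter of $w$ at the $s$-th mark. The word $W$ is one of $W_1,\dots,W_k$, so it has the same restriction to the $\ell$ chosen blocks. If $f^s=f^{s'}$, the two corresponding marks occupy the same place in their blocks. Hence the $s$-th and the $s'$-th letters of $w$ coincide, and $w$ is not mixed.
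\end{proof}

\begin{lemma}\label{commute}
If $w$ is mixed, then $w(m)$ and $w(m')$ commute for all $m,m'\in M$.
\end{lemma}

\begin{proof}
If $a,b\in M$ commute and $(h,k)$ is any letter, then $h_k(a)$ commutes with $b$. Indeed, it commutes with $h_k(b)$ and with each $h_l(b)$ for $l\ne k$, and $b=\prod_l h_l(b)$.

Write $w=u(f,i)v(f,j)u'$ with $i\ne j$, and let $a,b\in M$. Since $f_j(a)$ commutes with $f_i(b)$, so does $f_ivf_j(a)$, by the previous paragraph. This element lies in $f_i(M)$, so it also commutes with $f_l(b)$ for $l\ne i$. Hence it commutes with $b$. Thus $w(M)$ is the image under $u$ of a set of central elements of $M$.
\end{proof}

\begin{Prop}\label{group}
Every displacement induces a self-map of $\Ab$, and these maps form an abelian group $G$ of permutations of $\Ab$. If $w(m)=w(m')$ for all mixed words $w$, then $m$ and $m'$ induce the same element of $G$.
\end{Prop}

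\begin{proof}
By \eqref{translate}, each $m\in M$ preserves $\vartheta_A$, and the induced map depends only on the elements $w(m)$ with $w$ mixed. For such $w$, Lemma \ref{bijective} gives $w(m^{|A|!})=w(1)$, and Lemma \ref{commute} gives $w(mm')=w(m'm)$.
\end{proof}

We shall write $G$ additively.

\begin{lemma}\label{independence}
Let $X$ and $W$ be algebras, and let $\Psi\colon X\times X\times W\times A\to A$ be a homomorphism such that $\Psi(y,y,b,x)=x$ for all $y,b,x$. Then $\Psi(y,y',b,-)$ is a displacement, and the element of $G$ that it induces does not depend on $b$.
\end{lemma}

\begin{proof}
Using $X\times W$ as parameter algebra, we see that $H((y,y'),b)=\Psi(y,y',b,-)$ defines a homomorphism $H\colon X^2\times W\to M$. Fix $o$ in the diagonal of $X^2$, and let the letters act on $X^2$ by $f_i(s)=f(o,\dots,s,\dots,o)$. Since $H(o,b)=1$ for all $b$,
$$H(f_i(s),f(b_1,\dots,b_n))=f_iH(s,b_i).$$
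Taking all the $b_k$ equal gives the first of the following formulas, and the second then follows:
\begin{equation}\label{two}
H(f_i(s),b)=f_iH(s,b),\qquad f_iH(s,f(b_1,\dots,b_n))=f_iH(s,b_i).
\end{equation}
Let $w=u(f,i)v(f,j)u'$ with $i\ne j$, and put $b=f(b_1,\dots,b_n)$. By the first formula,
$$wH(s,b)=uf_i\,H(vf_ju'(s),b)=uf_ivf_j\,H(u'(s),b).$$
By \eqref{two}, the middle term equals $wH(s,b_i)$ and the last term equals $wH(s,b_j)$. Since $b_i$ and $b_j$ are arbitrary, $wH(s,-)$ is constant. We conclude by Proposition \ref{group}.
\end{proof}

\begin{Prop}\label{linear}
For every decomposition operation $p$ of $A$ there is an idempotent endomorphism $P$ of the group $G$ such that, for all $g,g'\in G$ and $x,x'\in\Ab$,
\begin{equation}\label{equivariance}
p(gx,g'x')=\big(Pg+(1-P)g'\big)\,p(x,x').
\end{equation}
In particular, every element of $G$ commutes with $p$.
\end{Prop}

\begin{proof}
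Let $\Phi$ be a family that exhausts $M$. Lemma \ref{independence} applies to
$$\Psi(y,y',b,z)=p\big(\Phi(y,y',p(z,b)),z\big).$$
So for $g\in G$ and $b\in\Ab$ the map $z\mapsto p(g\,p(z,b),z)$ belongs to $G$ and does not depend on $b$. Call it $Pg$. Choosing $b=x$ and $z=p(x,x')$, we find
$$p(gx,x')=(Pg)\,p(x,x'),\qquad\text{and in particular}\qquad (Pg)x=p(gx,x).$$
It follows that $P$ is additive and idempotent. The operation $p^c$ gives in the same way an endomorphism $P'$ with $p(x,g'x')=(P'g')\,p(x,x')$. Finally $gx=p(gx,gx)=(Pg+P'g)x$ for all $x$, so $P'=1-P$.
\end{proof}

\section{Preservation of weights}\label{sec-weights}

\noindent{\bf Convention.} We fix two decompositions $A\cong B_1\times B_2\cong C_1\times C_2$, with decomposition operations $p$ and $q$. The corresponding endomorphisms of $G$ are $P$ and $Q$. We also fix a finite algebra $T$, not necessarily idempotent.
\vspace{3mm}

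The operations $p,q$ and the group $G^T$ act pointwise on the set $\Ab^{\,T}$ of all maps $T\to\Ab$, and \eqref{equivariance} remains valid there. The \emph{weight} of $x\in\Ab^{\,T}$ is
$$\mu(x)=|\{h\in\hom(T,A)\mid\pi h=x\}|.$$
The map $(h,h')\mapsto(p(h,h'),p(h',h))$ is an involution of $\hom(T,A)^2$, and it covers the analogous involution of $(\Ab^{\,T})^2$. The same holds for $q$. Therefore
\begin{equation}\label{weights}
\mu(x)\mu(y)=\mu(p(x,y))\,\mu(p(y,x))=\mu(q(x,y))\,\mu(q(y,x)).
\end{equation}
So the set $S=\{x\mid\mu(x)>0\}$ is closed under $p$ and $q$. It also contains the constant maps. Put $\lambda=\log\mu$ on $S$, and consider the group
$$N=\{g\in G^T\mid gS=S\text{ and }\lambda(gx)=\lambda(x)\text{ for all }x\in S\}.$$

\begin{lemma}\label{submodule}
The group $N$ is stable under $P$ and $Q$.
\end{lemma}

\begin{proof}
Write $S=S_1\times S_2$ according to $p$. Fixing $y$ in \eqref{weights} shows that $\lambda(x_1,x_2)=\lambda_1(x_1)+\lambda_2(x_2)$ for suitable functions $\lambda_i$. An element $g\in N$ commutes with $p$, so it acts on $S$ as a product $g_1\times g_2$ of permutations, and $Pg$ acts as $g_1\times 1$. Now
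$$\lambda_1(g_1x_1)-\lambda_1(x_1)=\lambda_2(x_2)-\lambda_2(g_2x_2),$$
so the left-hand side is constant. Its sum over $S_1$ is zero, hence it vanishes and $Pg\in N$. The case of $Q$ is the same.
\end{proof}

Consider the term
$$\psi(y,y',x)=p\big(x,\,q(p(y,x),p(y',x))\big).$$
It defines a family of displacements of $A$, with parameter algebra $A$. Thus for $y,y'\in\Ab^{\,T}$ the map $\psi(y,y',-)$ is given by an element of $G^T$.

\begin{lemma}\label{invariance}
If $y,y'\in S$, then $\psi(y,y',-)\in N$.
\end{lemma}

\begin{proof}
Put $g=\psi(y,y',-)$ and $g'=\psi(y',y,-)$. These injective maps send $S$ into $S$, so they permute it. Write again $S=S_1\times S_2$ according to $p$. The map $g$ commutes with $p$ and fixes first coordinates, so it has the form $1\times g_2$. Hence the function
$$\nu(x)=\lambda(gx)-\lambda(x)$$
depends only on the second coordinate of $x$. Since $g$ commutes with $q$, equation \eqref{weights} gives
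$$\nu(q(a,b))+\nu(q(b,a))=\nu(a)+\nu(b)\qquad(a,b\in S).$$
Take $a=p(y,x)$ and $b=p(y',x)$. Both have the second coordinate of $x$, while $q(a,b)$ and $q(b,a)$ have those of $gx$ and $g'x$. Thus
$$\nu(gx)+\nu(g'x)=2\nu(x).$$
If $\nu$ attains its maximum at $x$, it therefore does so on the whole cycle of $g$ through $x$. The sum of $\nu$ over any cycle of $g$ is zero, so this maximum is $0$. As the sum of $\nu$ over $S$ is also zero, $\nu=0$.
\end{proof}

Let $O=S/N$ be the set of orbits. By \eqref{equivariance} and Lemma \ref{submodule}, $p$ and $q$ induce rectangular operations on $O$. The weight $\mu$ is well defined on $O$.

\begin{Prop}\label{four}
There is a bijection $O\cong O_{11}\times O_{12}\times O_{21}\times O_{22}$ under which
$$p(x,y)=(x_{11},x_{12},y_{21},y_{22}),\qquad q(x,y)=(x_{11},y_{12},x_{21},y_{22}).$$
\end{Prop}

\begin{proof}
On $O$, write $\alpha_i$ for the relation of having the same $i$-th coordinate with respect to $p$, and $\beta_j$ for the analogous relation for $q$. We first establish two properties.

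\smallskip
(I) \emph{The classes of $\alpha_1$ and $\alpha_2$ are closed under $q$, and those of $\beta_1$ and $\beta_2$ are closed under $p$.}

By Lemma \ref{invariance}, the identity $\psi(y,y',x)=x$ holds in $O$. If $a\,\alpha_2\,b$, it gives $a=\psi(a,b,a)=p(a,q(a,b))$, that is, $q(a,b)\,\alpha_2\,a$. The definitions of $S$ and $N$ do not involve $p$ and $q$. So we may replace $p$ by $p^c$, or $q$ by $q^c$, or exchange $p$ and $q$, and this gives the other three statements.

\smallskip
(II) \emph{If $a\,\alpha_1\,c$, then $q\big(a,p(q(b,c),q(b,a))\big)\ \alpha_1\ a$ for every $b$.}

Lemma \ref{independence} applies to the term
$$\chi(y,y',b,x)=p\Big(q\Big(p(x,y),\ p\big(q(b,p(x,y')),\,q(b,p(x,y))\big)\Big),\ x\Big),$$
which reduces to $x$ when $y=y'$. So $\chi$ does not depend on $b$ in $\Ab$, hence neither in $S$ nor in $O$. For $a\,\alpha_1\,c$ we have
$$\chi(a,c,b,a)=p\Big(q\big(a,p(q(b,c),q(b,a))\big),\,a\Big).$$
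For $b=a$ this equals $a$, since $q(a,c)\,\alpha_1\,a$ by (I). It therefore equals $a$ for every $b$, which is (II).

\smallskip
We now claim that
\begin{equation}\label{claim}
a\,\alpha_1\,c\ \text{ and }\ b\,\beta_2\,a\qquad\text{imply}\qquad q(b,c)\,\alpha_1\,b.
\end{equation}
Suppose first that also $b\,\alpha_2\,a$, and put $u=p(q(b,c),b)$. Since $q(b,a)=b$, property (II) gives $q(a,u)\,\alpha_1\,a$. Since $u\,\alpha_2\,b\,\alpha_2\,a$, property (I) gives $q(a,u)\,\alpha_2\,a$. So $q(a,u)=a$, whence $u\,\beta_2\,a\,\beta_2\,b$. Also $u\,\beta_1\,b$ by (I), because $q(b,c)\,\beta_1\,b$. Thus $u=b$, which means that $q(b,c)\,\alpha_1\,b$.

In general put $d=p(b,a)$. Then $d\,\alpha_2\,a$, and $d\,\beta_2\,a$ by (I). The case just treated gives $q(d,c)\,\alpha_1\,d\,\alpha_1\,b$. By (I) again, $q(b,c)=q(b,q(d,c))\,\alpha_1\,b$. This proves \eqref{claim}.

Taking $b=q(x,a)$ in \eqref{claim}, we see that $a\,\alpha_1\,c$ implies $q(x,a)\,\alpha_1\,q(x,c)$ for every $x$. Using the same result for $q^c$ and for $p^c$, we conclude that $q$ preserves $\alpha_1$ and $\alpha_2$. So $q$ acts componentwise on $O=O/\alpha_1\times O/\alpha_2$. It induces a rectangular operation on each $O/\alpha_i$, and this gives the splitting $O/\alpha_i\cong O_{i1}\times O_{i2}$.
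\end{proof}

\section{Unique factorization}

We keep the notation of the previous section and fix $e\in\Ab$. The constant map with value $e$, and its orbit in $O$, are also denoted by $e$.

Let $d(x,y)$ be a binary term in $p$ and $q$. We attach three objects to it:
\begin{itemize}
\item the endomorphism $d^\circ(x)=d(x,e)$ of $\Ab$, which also acts on $S$ and on $O$;
\item an endomorphism $[d]$ of $G$, which is a polynomial in $P$ and $Q$ obtained from \eqref{equivariance} by induction on $d$, such that
$$d(gx,g'y)=\big([d]g+(1-[d])g'\big)\,d(x,y);$$
\item the set $I(d)\subseteq\{11,12,21,22\}$ of the coordinates of $O$ that $d$ takes from its first argument, computed from the formulas of Proposition \ref{four}.
\end{itemize}
Put $(dd')(x,y)=d(d'(x,y),y)$ and $d^c(x,y)=d(y,x)$. Then
$$(dd')^\circ=d^\circ d'^\circ,\qquad[dd']=[d][d'],\qquad I(dd')=I(d)\cap I(d'),$$
while $[d^c]=1-[d]$ and $I(d^c)$ is the complement of $I(d)$.

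Write $p_1=p$, $p_2=p^c$, $q_1=q$, $q_2=q^c$, and $P_i=[p_i]$, $Q_j=[q_j]$. The term
$$\gamma(x,y)=p\big((p_1q_1p_1)(x,y),\,(p_2q_2p_2)(x,y)\big)$$
has $I(\gamma)=\{11,22\}$ and
$$\Gamma:=[\gamma]=P_1Q_1P_1+P_2Q_2P_2=1-P-Q+PQ+QP.$$
This is the classical closeness operator of a pair of projections \cite{Dav}. The first expression shows that $\Gamma$ commutes with $P$. The second is symmetric in $P$ and $Q$, so $\Gamma$ commutes with $Q$ too. Put $\Gamma_{ij}=\Gamma$ for $i=j$ and $\Gamma_{ij}=1-\Gamma$ for $i\ne j$. Then
\begin{equation}\label{corner}
P_iQ_jP_i=\Gamma_{ij}P_i,\qquad Q_jP_iQ_j=\Gamma_{ij}Q_j.
\end{equation}

Choose $\omega\ge1$ such that the $\omega$-th power of every self-map of $\Ab$ or of $G$ is idempotent. Define
$$h_{ij}=\begin{cases}\gamma^\omega&\text{if }i=j,\\(\gamma^\omega)^c&\text{if }i\ne j,\end{cases}\qquad r_{ij}=(p_ih_{ij})^\omega,\qquad s_{ij}=(q_jh_{ij})^\omega.$$
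These terms do not depend on $T$. The endomorphism $H_{ij}=[h_{ij}]$ is $\Gamma^\omega$ or $1-\Gamma^\omega$, an idempotent commuting with $P$ and $Q$. Hence
$$[r_{ij}]=P_iH_{ij},\qquad[s_{ij}]=Q_jH_{ij},\qquad I(r_{ij})=I(s_{ij})=\{ij\}.$$
By Fitting's lemma, $\Gamma$ is bijective on $\Gamma^\omega G$ and nilpotent on $(1-\Gamma^\omega)G$. So $\Gamma_{ij}$ is bijective on $H_{ij}G$ in all cases.

If $d$ is one of the terms $p_i,q_j,r_{ij},s_{ij}$, then $d^\circ$ is idempotent. For these terms we put
$$S_d=d^\circ(S)=\{x\in S\mid d^\circ(x)=x\},\qquad N_d=[d]N\subseteq N.$$
We let $O_d$ be the set of points of $O$ that agree with $e$ outside $I(d)$.

\begin{lemma}\label{orbits}
The group $N_d$ acts on $S_d$, and the projection $S\to O$ induces a bijection $S_d/N_d\to O_d$.
\end{lemma}

\begin{proof}
For $g\in N$ and $x\in S_d$ we have $d^\circ(gx)=([d]g)x$. So $N_d$ preserves $S_d$. If $gx$ also lies in $S_d$, then $gx=([d]g)x$ belongs to the $N_d$-orbit of $x$. Finally, the image of $S_d$ in $O$ is $d^\circ(O)=O_d$.
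\end{proof}

\begin{lemma}\label{bijections}
The following maps are bijections:
\begin{enumerate}
\item $S_{r_{ij}}\to S_{s_{ij}}$, \ $x\mapsto s_{ij}^\circ(x)$;
\item $S_{r_{i1}}\times S_{r_{i2}}\to S_{p_i}$, \ $(x,y)\mapsto p_i^\circ(h_{i1}(x,y))$;
\item $S_{s_{1j}}\times S_{s_{2j}}\to S_{q_j}$, \ $(x,y)\mapsto q_j^\circ(h_{1j}(x,y))$.
\end{enumerate}
The first one preserves weights. In $(2)$ and $(3)$, the image $z$ of $(x,y)$ satisfies $\mu(z)\mu(e)=\mu(x)\mu(y)$.
\end{lemma}

\begin{proof}
A map between sets with group actions is surjective if it is equivariant along a surjective morphism of groups and is surjective on orbits. In each case we apply this remark, together with Lemma \ref{orbits}, to the given map and to a map in the opposite direction. Since the sets are finite, the given map is then bijective.

$(1)$ The map is equivariant along $Q_j\colon P_iH_{ij}N\to Q_jH_{ij}N$. In the opposite direction, $r_{ij}^\circ$ is equivariant along $P_i$. By \eqref{corner}, both composites of these morphisms of finite groups are restrictions of $\Gamma_{ij}$ to subgroups of $H_{ij}G^T$, so they are injective. Both morphisms are therefore bijective. On orbits, both maps induce the identity of $O_{r_{ij}}=O_{s_{ij}}$. In particular they preserve weights.

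$(2)$ Since $H_{i1}+H_{i2}=1$, we have $N_{p_i}=N_{r_{i1}}\oplus N_{r_{i2}}$. The map is equivariant along the isomorphism $(g,g')\mapsto g+g'$. In the opposite direction, $z\mapsto(r_{i1}^\circ(z),r_{i2}^\circ(z))$ is equivariant along the inverse isomorphism. On orbits, the first map takes the coordinate $i1$ from $x$ and the coordinate $i2$ from $y$, and the second map is its inverse. Finally, $z$ has the same orbit as $q(x,y)$, and $q(y,x)$ has the orbit $e$. The formula for the weights thus follows from \eqref{weights}.

$(3)$ This is proved as $(2)$, with the roles of $p$ and $q$ exchanged.
\end{proof}

\begin{Prop}\label{refinement}
If $B_1\times B_2\cong C_1\times C_2$, then there are algebras $D_{ij}$ such that
$$B_i\sim D_{i1}\times D_{i2},\qquad C_j\sim D_{1j}\times D_{2j}\qquad(i,j\in\{1,2\}).$$
\end{Prop}

\begin{proof}
Let $A=B_1\times B_2$. For $d$ among $p_i,q_j,r_{ij},s_{ij}$, consider the subalgebra $A_d=\pi^{-1}(d^\circ(\Ab))$ of $A$, and let $F=\pi^{-1}(e)$. These algebras do not depend on $T$, and for every $T$
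$$|\hom(T,A_d)|=\sum_{x\in S_d}\mu(x),\qquad|\hom(T,F)|=\mu(e).$$
Put $D_{ij}=A_{r_{ij}}$. Lemma \ref{bijections} and Theorem \ref{lovasz} give
$$A_{s_{ij}}\cong D_{ij},\qquad A_{p_i}\times F\cong D_{i1}\times D_{i2},\qquad A_{q_j}\times F\cong D_{1j}\times D_{2j}.$$
By Lemma \ref{theta}, $F$ is $\Z$-trivial, and $A_{p_1}$ is the product of $B_1$ with a class of $\vartheta_{B_2}$, which is $\Z$-trivial too. So $A_{p_1}\times F\sim B_1$. In the same way $A_{p_2}\times F\sim B_2$ and $A_{q_j}\times F\sim C_j$.
\end{proof}

\begin{corollary}\label{all-prime}
Every indecomposable algebra is prime.
\end{corollary}

\begin{proof}
Let $B_1$ be indecomposable. If it is $\Z$-trivial, apply Propositions \ref{trivial} and \ref{prime}. Otherwise it is reduced. Suppose that $B_1\times B_2\cong C_1\times C_2$. Propositions \ref{refinement} and \ref{reduced} give
$$B_1\cong D_{11}^*\times D_{12}^*,\qquad C_j^*\cong D_{1j}^*\times D_{2j}^*.$$
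Hence $B_1\cong D_{1j}^*$ for some $j$. So $B_1$ divides $C_j^*$, and therefore $C_j$.
\end{proof}

\begin{theorem}\label{main}
Every finite idempotent algebra is uniquely factorable. Equivalently, for any signature, the isomorphism classes of non-empty finite idempotent algebras form a free commutative monoid under direct product.
\end{theorem}

\begin{proof}
A decomposition into indecomposable factors exists by finiteness, and its factors are idempotent. Let $B_1\times\dots\times B_k\cong C_1\times\dots\times C_l$ be two such decompositions. If $k=0$, then $l=0$. Otherwise, by Corollary \ref{all-prime}, $B_1$ divides some $C_j$, so $B_1\cong C_j$. We cancel this factor by Theorem \ref{lovasz} and conclude by induction on $k$.
\end{proof}

When no trivial objects are present, the argument also applies to algebras that are not idempotent. Recall that a \emph{Taylor term} \cite{Tay} of a variety is an idempotent term $t$ satisfying a set of identities in $t$ that no projection on a two-element set satisfies. In the last statement we drop the convention that algebras are idempotent, and we allow constants in the signature.

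\begin{theorem}\label{taylor}
In a variety with a Taylor term, every finite algebra having a one-element subalgebra is uniquely factorable.
\end{theorem}

\begin{proof}
Let $A\cong B_1\times B_2\cong C_1\times C_2$ be a finite algebra of the variety, with a one-element subalgebra $\{e\}$. We apply the previous results to the idempotent reduct $(A,t)$, where $t$ is the Taylor term. No algebra $n_\tau$ with $n>1$ satisfies the identities of $t$. So the classes of $\vartheta$ are singletons, by Lemma \ref{theta} and Proposition \ref{trivial}, and $\Ab=A$.

Take for $T$ the one-element algebra, so that $S=A$. The maps $d^\circ$, and the maps of Lemma \ref{bijections}, are built from $p$, $q$ and the constant $e$. They are therefore homomorphisms for the full signature. Hence the sets $D_{ij}=S_{r_{ij}}$ are subalgebras of $A$ containing $e$, and
$$B_i\cong S_{p_i}\cong D_{i1}\times D_{i2},\qquad C_j\cong S_{q_j}\cong D_{1j}\times D_{2j}.$$
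The finite algebras of the variety that have a one-element subalgebra are closed under finite products and direct factors. By the last display, the indecomposable ones are prime within this class. Theorem \ref{lovasz} provides cancellation in the class, and we conclude as in Theorem \ref{main}.
\end{proof}

\end{document}
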